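\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\def\bR{{\mathbf{R}}}
\def\bE{{\mathbf{E}}}
\def\cN{{\cal N}}
\def\sI{{\mathsf I}}
\def\KL{{\rm KL}}
\def\Var{{\rm Var}}
\def\Prob{{\rm Prob}}
\def\Risk{{\rm Risk}}
\def\Mod{{\rm Mod}}
\def\Iso{{\rm Iso}}
\def\Spr{{\rm Spr}}
\def\law{{\rm law}}
\def\e{{\rm e}}
\def\qed{\hfill$\Box$}

\title{Minimax Recovery of Arbitrary Functions on Arbitrary Sets:\\ an Isoperimetric Modulus of Continuity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We characterize, up to a polylogarithmic factor in the number of observations, the minimax risk of recovering an arbitrary function of a signal known to belong to an arbitrary set. No convexity, smoothness or symmetry is assumed. The observations may follow the Gaussian, Poisson or Discrete scheme, or be i.i.d.\ with densities admitting an integrable envelope. The risk is the largest spread of the function under an ``opaque'' prior, that is, a prior satisfying a strong data processing inequality. In the Gaussian scheme one can use instead the priors whose Gaussian smoothing satisfies a Poincar\'e inequality. For a linear function on a convex set, the resulting quantity reduces to the Donoho--Liu modulus of continuity. The main step shows that polylogarithmically many batches of observations suffice to split any prior into opaque ones.
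\end{abstract}

\section{Introduction}
We begin with the Gaussian case. Suppose that we observe
\begin{equation}\label{gauss}
\omega=A(x)+\sigma\xi\qquad[\xi\sim\cN(0,I_m)]
\end{equation}
and want to recover $f(x)$, knowing only that the signal $x$ belongs to a set $X$. The set $X$ and the mappings $A:X\to\bR^m$ and $f:X\to\bR$ are given and {\sl completely arbitrary}. What accuracy is achievable?

Call a finitely supported probability distribution $\pi$ on $X$ {\sl $s$-isoperimetric} if the random vector $y=A(x)+s\xi$, $x\sim\pi$, satisfies the Poincar\'e inequality
\begin{equation}\label{poinc}
\Var\{\psi(y)\}\leq 2s^2\,\bE\{\|\nabla\psi(y)\|_2^2\}\quad\hbox{for all smooth $\psi$ with $\bE\{\psi^2(y)\}<\infty$.}
\end{equation}
In words, the smoothed prior has, within factor 2, the spectral gap of the noise alone. Let $\Iso(s)$ be the supremum, over all such $\pi$, of half the distance between the 20\% and 80\% quantiles of $f(x)$. We prove that the smallest error achievable with probability $0.9$, uniformly in $x\in X$, satisfies\footnote{Throughout, $O(1)$ denotes positive absolute constants.}
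\begin{equation}\label{headline}
\Iso(\sigma/3)\;\leq\;\Risk^*\;\leq\;\Iso\big(O(1)\,\sigma\ln(2m)\big).
\end{equation}
Thus the only obstacle to recovering $f$ is a well-connected measure on $X$ under which $f$ varies. We obtain an analogous result for i.i.d.\ observations, which covers the Poisson and Discrete schemes, and for functions with values in Euclidean and metric spaces.

The idea of describing minimax risks by a geometric quantity goes back to Donoho and Liu \cite{DL}. For linear $f$ and convex $X$, the risk is given by the modulus of continuity, i.e., by the hardest two-point subproblem \cite{DL,Don,JN09,PW}. Up to logarithmic factors, this remains true for finite unions of convex sets \cite{CL04} and for $N$-convex functions on such unions in good observation schemes \cite{GJN,JN18}. Separable functions under convex constraints on the empirical distribution of the entries of $x$ are treated in \cite{PW}. When the entire distribution is to be recovered in the Hellinger metric, the relevant quantity is the local entropy \cite{LC,Bir}. In general the two-point bound fails, and by a power of the dimension already for $f(x)=\|x\|_2$ \cite{IS}. Nonlinear problems have therefore been solved one at a time, by pairing a specially designed estimate with specially designed priors \cite{IS,LNS,CL11}. We know of no earlier counterpart of the modulus of continuity that is valid for all $X$ and $f$.

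Our contribution has two parts. The first is the characterization of the risk. Unlike the identity ``minimax risk $=$ largest Bayes risk,'' it involves neither estimates nor posteriors: one maximizes the {\sl prior} spread of $f$ over a class of priors that does not depend on $f$. The second is the decomposition result behind it (Proposition \ref{prop:dec}). From polylogarithmically many batches of observations one can extract a statistic given which essentially {\sl no} feature of the signal can be learned from a further batch.

The lower bounds are the easy half, and their mechanism is known. Strong data processing inequalities originate in \cite{AG}, and their relation to Poincar\'e inequalities and Bayes risks in Gaussian noise is developed in \cite{KO,LZ}. What is new is that these lower bounds are always nearly attained. The proof uses the information bottleneck Lagrangian \cite{WW,TPB}, whose vanishing is equivalent to a strong data processing inequality \cite{AGKN}. Decompositions into concentrated or weakly correlated measures were obtained by Austin \cite{Aus} and Eldan \cite{Eld}, who control the entropy spent on the decomposition. We have to control the number of {\sl observations} spent on it.

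Generality has a price. The estimates of \cite{JN09,JN18} are computed by convex optimization. Ours come from the minimax theorem, and we make no claim about their computational complexity. We also do not determine the exact power of the logarithm. We show that at least one logarithm is needed for i.i.d.\ observations; whether any is needed in (\ref{headline}) is left open.

Section \ref{sec:prelim} introduces the observation schemes and opaque priors. Real-valued functions are considered in Section \ref{sec:real}, the decomposition in Section \ref{sec:dec}, and vector- and metric-valued functions in Section \ref{sec:vec}. The main proofs are in the Appendix.

\section{Preliminaries: observation schemes and opaque priors}\label{sec:prelim}
\subsection{Observation schemes}
An observation scheme (o.s.) is a family $\{p_x:x\in X\}$ of probability densities w.r.t.\ a $\sigma$-finite measure $P$ on a Polish space $\Omega$. We write $\omega^K=(\omega_1,...,\omega_K)$ for $K$ independent observations drawn from $p_x$. We consider two types of schemes:
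\begin{itemize}
\item[{\bf (G)}] the {\sl Gaussian o.s.} (\ref{gauss});
\item[{\bf (E)}] {\sl o.s.\ with envelope}: $p_x\leq\bar p$ for all $x\in X$, where $D:=\int\bar p\,dP<\infty$.
\end{itemize}
The loss in the number of observations will be of order
\[
\vartheta(K,\delta)=\left\{\begin{array}{ll}\ln^2(2m/\delta),&\hbox{case (G)},\\ \ln^3(2KD/\delta),&\hbox{case (E)},\end{array}\right.
\qquad\vartheta(K):=\vartheta(K,1).
\]
The following schemes are of type (E).
\begin{enumerate}
\item {\sl Discrete o.s.}: any family of distributions on $d$ symbols. Here $D\leq d$.
\item {\sl Density models}: any family of densities bounded by $D$ w.r.t.\ a probability measure.
\item {\sl Poisson o.s.}: $\omega$ has independent Poisson entries with mean vector $\mu(x)\leq\bar\mu$. Let $h\geq\sum_i\bar\mu_i$ be a positive integer. By sufficiency, one observation is equivalent to $h$ observations with mean $\mu(x)/h$. The latter have the envelope $\prod_i(\bar\mu_i/h)^{\omega_i}/\omega_i!$, so that $D\leq\e$. Our results thus apply with $Kh$ in place of $KD$ in $\vartheta$.
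\end{enumerate}

\subsection{Opaque priors}
A {\sl prior} is a finitely supported probability distribution $\pi$ on $X$. A {\sl feature} of $x\sim\pi$ is a finite-valued random variable $U$ generated from $x$, possibly at random, and conditionally independent, given $x$, of the observations under consideration. We denote by $\pi_U$ the conditional distribution of $x$ given $U$, by $\sI$ the mutual information, and by $\KL$ the Kullback--Leibler divergence.

We call $\pi$ {\sl $K$-opaque} if
\begin{equation}\label{opaque}
\sI(U;\omega^K)\leq\tfrac14\,\sI(U;x)\quad\hbox{for every feature $U$.}
\end{equation}
For example, suppose that the distributions of $\omega^K$ under $x'$ and $x''$ are within total variation distance $1/4$. Then every prior on $\{x',x''\}$ is $K$-opaque, because $\omega^K$ can be generated by first tossing a coin which, with probability $3/4$, tells us to ignore $x$. We use the following standard consequence of (\ref{opaque}), cf.\ \cite{AG}.

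\begin{lemma}\label{lem:var}
Let $\pi$ be $K$-opaque. Then for every $u:X\to\bR$ and every square integrable $\psi(\omega^K)$,
\[
\Var\{\bE[u|\omega^K]\}\leq\tfrac14\Var\{u\},\qquad\Var\{\bE[\psi|x]\}\leq\tfrac14\Var\{\psi\}.
\]
\end{lemma}
{\bf Proof.} Assume $\bE u=0$, and let $U=\pm1$ with conditional probabilities $\frac12(1\pm\tau u(x))$. As $\tau\to0$,
\[
\sI(U;x)=\tfrac{\tau^2}2\Var\{u\}+O(\tau^4),\qquad\sI(U;\omega^K)=\tfrac{\tau^2}2\Var\{\bE[u|\omega^K]\}+O(\tau^4),
\]
which gives the first inequality. For $u=\bE[\psi|x]$ we have $\Var\{u\}={\rm Cov}(\bE[u|\omega^K],\psi)\leq\frac12\sqrt{\Var\{u\}\Var\{\psi\}}$, which gives the second. \qed

\section{Recovering real-valued functions}\label{sec:real}
\subsection{The problem}
We are given an o.s.\ of type (G) or (E) and a function $f:X\to\bR$. A (possibly randomized) estimate $\widehat f(\omega^K)$ is {\sl $(\rho,\epsilon)$-reliable} if, for every $x\in X$, the $p_x$-probability of the event $|\widehat f-f(x)|>\rho$ is at most $\epsilon$. The minimax $\epsilon$-risk $\Risk^*_\epsilon(K)$ is the infimum of those $\rho$ for which such an estimate exists.

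We define the {\sl spread} of $f$ under a prior $\pi$, and the {\sl modulus} of the problem, by
\begin{align*}
\Spr(f,\pi)&=\max\left\{\tfrac12(b-a):\ \pi\{f\leq a\}\geq\tfrac15,\ \pi\{f\geq b\}\geq\tfrac15\right\},\\
\Mod(K)&=\sup\left\{\Spr(f,\pi):\ \pi\hbox{ is $K$-opaque}\right\}.
\end{align*}

\subsection{Main result}
\begin{proposition}\label{prop:main}
For all $X$ and $f$, all $K\geq1$ and all $\epsilon\in(0,1/10]$:
\par{\rm (i) [lower bound]} $\ \Mod(K)\leq\Risk^*_\epsilon(K)$;
\par{\rm (ii) [attainability]} $\ \Risk^*_\epsilon(K')\leq\Mod(K)$ whenever $K'\geq O(1)\,\vartheta(K)\ln(1/\epsilon)\,K$.
\end{proposition}
The proof is given in Section \ref{pr:main}. As in \cite{JN18}, the loss is in the number of observations, and there is no loss in the risk itself.

For $f$ taking values 0 and 1, the proposition is a criterion for testing two arbitrary composite hypotheses. If some $K$-opaque prior gives mass at least $1/5$ to each hypothesis, then $K$ observations are not enough to test them with error probabilities $\leq1/10$. If there is no such prior, then $O(1)\vartheta(K)K$ observations are enough.

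In the Gaussian o.s., opacity can be replaced by a geometric condition. Recall that $\Iso(s)$ is the supremum of $\Spr(f,\pi)$ over the priors satisfying (\ref{poinc}).
\begin{proposition}\label{prop:iso}
In the o.s.\ {\rm (\ref{gauss})} with a single observation, for every $\epsilon\in(0,1/10]$ and every $s\geq O(1)\,\sigma\ln(2m)\sqrt{\ln(1/\epsilon)}$ one has
\[
\Iso(\sigma/3)\leq\Risk^*_\epsilon(1)\leq\Iso(s).
\]
\end{proposition}
The proof is given in Section \ref{pr:iso}.

\subsection{Illustration}
To bound the risk from above, it now suffices to substitute suitable functions into (\ref{poinc}) or (\ref{opaque}). These functions may depend on the prior. The first two examples show how this recovers two classical answers of different nature.

\paragraph{The two-point modulus.} Let $X$ be convex, let $A$ be affine, and let all sets $\{f\leq a\}$ and $\{f\geq b\}$ be convex; for example, $f$ may be linear. Set $w(r)=\sup\{f(x')-f(x''):\|A(x')-A(x'')\|_2\leq r\}$. Then
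\[
\tfrac12w(s/2)\leq\Iso(s)\leq\tfrac12w(4s).
\]
Indeed, the uniform prior on two points with $\|A(x')-A(x'')\|_2\leq s/2$ is 1-opaque at noise level $s$, and hence is $s$-isoperimetric (Section \ref{pr:iso}). Conversely, (\ref{poinc}) with linear $\psi$ gives ${\rm Cov}\{A(x)\}\preceq s^2I_m$. Conditioning on an event of probability $\geq1/5$ therefore moves the mean of $A(x)$ by at most $2s$. It remains to take $x'=\bE[x|f\geq b]$ and $x''=\bE[x|f\leq a]$.

\paragraph{The Euclidean norm.} Let $X=\bR^m$, $A(x)=x$ and $f(x)=\|x\|_2$. Let $\mu$ and $\tau^2$ be the mean and the variance of $\|x\|_2^2$ under an $s$-isoperimetric prior. Taking $\psi(y)=\|y\|_2^2$ in (\ref{poinc}), we get $\tau^2\leq8s^2(\mu+ms^2)$. By the Chebyshev inequality,
\[
\Spr(f,\pi)\leq O(1)\min[\sqrt\tau,\tau/\sqrt\mu]\leq O(1)\,s\,m^{1/4}.
\]
This is the correct rate \cite{IS}, whereas two-point priors yield only $O(1)s$.

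\paragraph{A logarithm is necessary.} Let $X=\{0,1\}^d$, let $\omega=(i,x_i)$ with $i$ uniform on $\{1,...,d\}$, and let $f(x)\in\{0,1\}$ be the parity of $x$. Here $D=2$. Unless $\pi$ is a point mass, some coordinate $U=x_i$ is nonconstant, and then $\sI(U;\omega^d)\geq(1-1/\e)\sI(U;x)$. Hence $\Mod(d)=0$.

On the other hand, $K'\leq\frac12d\ln d$ observations miss some coordinate with probability tending to 1 as $d\to\infty$. In that event, under the uniform prior, they carry no information on the parity. Thus $\Risk^*_{1/10}(K')\geq1/2$ for large $d$, and $\vartheta(K)$ in Proposition \ref{prop:main} cannot be replaced by $o(\ln(KD))$.

\section{Splitting a prior into opaque ones}\label{sec:dec}
\subsection{Outline}
Suppose that $f$ is nearly constant under every opaque prior. To recover $f$, it would be enough to learn about $x$ until the posterior becomes opaque. Conditioning on the raw observations does not achieve this, since in high dimension some part of the sample is typically ambiguous, and the ambiguity is a feature that the next batch resolves. Learning such features one at a time, each from a new batch, may require a number of batches polynomial in the dimension.

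We therefore measure all learnable features at once, by the largest amount by which an inequality of type (\ref{opaque}) is violated. Conditioning on a maximally violating feature $U$ would remove the violation, but $U$ is a function of the unknown signal. We {\sl imitate} $U$ by a draw $W$ from its posterior distribution given a larger batch.

The difficulty is that $W$ partly describes the noise in that batch, so that it may be less informative than $U$ about fresh observations. The key point is that $W$ is then also less informative about $x$. This gain pays for the loss, provided that the fresh batch is slightly enlarged. As a result, the violation can be halved at each step, and logarithmically many steps make it negligible.

\subsection{Construction}\label{sec:constr}
We fix $K\geq1$ and $\delta\in(0,1]$, and set $\eta=1/16$ and $T=11K$.

\paragraph{The potential.} For $t>0$, let $S_t$ denote a {\sl fresh sample of size $t$}. In case (G), $S_t=A(x)+\sigma\xi/\sqrt t$. In case (E), $S_t$ consists of $N_t$ new observations, where $N_t\sim\hbox{Poisson}(t)$ is independent of everything else. For a prior $\pi$ we put
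\[
\Phi_t(U)=\sI(U;S_t)-\eta\,\sI(U;x),\qquad G_t(\pi)=\max_U\Phi_t(U),
\]
the maximum being over all features. We have $\Phi_t(U)=F(\pi)-\bE F(\pi_U)$, where $F(\nu)$ is the mutual information between $x\sim\nu$ and $S_t$, minus $\eta$ times the entropy of $\nu$. Features correspond to finite convex decompositions of $\pi$, and $F$ is continuous on the simplex of distributions on the support of $\pi$. Hence the maximum is attained. Clearly $0\leq G_t(\pi)\leq\sI(x;S_t)$, and $G_t(\pi)$ is nondecreasing in $t$.

Let $W$ be any feature. Appending to $W$ a maximizer for $\pi_W$, we obtain a competitor in the definition of $G_t(\pi)$. Therefore
\begin{equation}\label{chain}
\bE\,G_t(\pi_W)\leq G_t(\pi)-\Phi_t(W).
\end{equation}

\paragraph{Control parameters.} These are
\[
\begin{array}{llll}
\hbox{(G):}&R=\lceil\log_2(16m/\delta)\rceil,&M=16TR,&\kappa=0;\\[2pt]
\hbox{(E):}&R=\lceil2\ln(64TD/\delta)\rceil,&M=16TR(R+3),&\kappa=TDR\,\e^{-R}.
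\end{array}
\]
In both cases $\gamma=1/R$ and $t_j=T(1+\gamma)^{-j}$, $0\leq j\leq R$. Note that $t_R\geq T/\e\geq4K$.

\paragraph{Imitation.} Given a prior $\pi$ and $t>0$, let $U$ maximize $\Phi_t$. The {\sl $t$-imitation} for $\pi$ is the random variable $W$ obtained by taking $M$ observations $\omega^M$ and drawing from the conditional distribution of $U$ given $\omega^M$. It is computed from the observations alone, and it is a feature with respect to fresh samples.
\begin{lemma}\label{lem:imit}
If $(1+\gamma)t\leq T$, then the $t$-imitation $W$ satisfies $\Phi_{(1+\gamma)t}(W)\geq G_t(\pi)-\kappa$.
\end{lemma}
The proof is given in Section \ref{pr:imit}.

\paragraph{The recurrence.} Given a prior $\pi$, we build $W=(W_0,...,W_R)$ as follows.
\begin{enumerate}
\item {\bf Initialization.} In case (E), $W_0$ is constant. In case (G), we partition the simplex of distributions on the support of $\pi$ into finitely many sufficiently small convex cells. We take $T$ observations and let $W_0$ be the cell containing the posterior.
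\item {\bf Step $j$, $1\leq j\leq R$.} Let $\pi^{j-1}$ be the conditional distribution of $x$ given $W_0,...,W_{j-1}$. If $G_{t_j}(\pi^{j-1})\leq\frac12G_{t_{j-1}}(\pi^{j-1})$, we let $W_j$ be constant. Otherwise $W_j$ is the $t_j$-imitation for $\pi^{j-1}$, computed from $M$ new observations.
\end{enumerate}
The total number of observations is at most $T+RM\leq O(1)\vartheta(K,\delta)K$.

\subsection{Decomposition: main result}
\begin{proposition}\label{prop:dec}
For every prior $\pi$, every $K\geq1$ and every $\delta\in(0,1]$, there exist a finite-valued randomized statistic $W$ of at most $O(1)\vartheta(K,\delta)K$ observations and a finite-valued random variable $U$, generated from $(x,W)$, such that
\par{\rm (i)} all conditional distributions $\pi_{W,U}$ of $x$ are $K$-opaque;
\par{\rm (ii)} $\sI(U;x|W)\leq\delta$.
\end{proposition}
The proof is given in Section \ref{pr:dec}. Although $U$ is not observed, (ii) says that knowing it would be of almost no use.

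\paragraph{Remark.} In case (G), the dimension enters the proof only through the bound $\bE\,G_T(\pi^0)\leq m$. If initialization is skipped, we have instead $G_T(\pi)\leq11\,\sI(x;\omega^K)$. Hence $m$ in $\vartheta$ can be replaced by any $C\geq1$ that bounds $\sI(x;\omega^K)$ for all priors. For finite $X$, the loss in the number of observations is thus at most of order $\ln^2\ln(10\,{\rm Card}\,X)$, whatever the dimension.

\section{Recovering vector- and metric-valued functions}\label{sec:vec}
The same priors govern the recovery of the signal itself, or of any image of it. We consider two settings.

In the first, $f:X\to\bR^k$ has a range of finite Euclidean diameter $\ell$. We denote by ${\cal R}^*(K)$ the minimax value of $\bE\|\widehat f(\omega^K)-f(x)\|_2^2$, and by $V(K)$ the supremum of $\bE\|f(x)-\bE f(x)\|_2^2$ over $K$-opaque priors.

In the second, $f$ takes values in a compact metric space, and the $\epsilon$-risk is measured in its metric. We denote by $\overline{\Mod}(K)$ the supremum, over $K$-opaque priors, of the smallest radius of a closed ball containing $f(x)$ with probability $\geq3/5$.

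\begin{proposition}\label{prop:vec}
{\rm (i) [quadratic risk]} For every $\delta\in(0,1]$ and $K'\geq O(1)\vartheta(K,\delta)K$,
\[
\tfrac34V(K)\leq{\cal R}^*(K),\qquad{\cal R}^*(K')\leq V(K)+\delta\ell^2.
\]
{\rm (ii) [metric loss]} Let $\epsilon$ and $K'$ be as in Proposition \ref{prop:main}. Let $J=\lceil O(1)\ln(2m)\rceil$ in case {\rm (G)} and $J=\lceil O(1)\ln(2KD)\rceil$ in case {\rm (E)}. Then
\[
\frac1{2J}\overline{\Mod}(K)\leq\Risk^*_{1/(10J)}(K),\qquad\Risk^*_\epsilon(K')\leq3\,\overline{\Mod}(K).
\]
\end{proposition}
The proof is given in Section \ref{pr:vec}.

\appendix
\section{Proofs}
\subsection{Proof of Lemma \ref{lem:imit}}\label{pr:imit}
Let $t^+=(1+\gamma)t\leq T$, and set
\[
\Delta=\sI(W;\omega^M|x),\qquad\Delta'=\sI(U;x)-\sI(U;\omega^M)\geq0.
\]
The pairs $(W,\omega^M)$ and $(U,\omega^M)$ have the same distribution, and $W$ is conditionally independent of $x$ given $\omega^M$. Hence $\sI(U;\omega^M)=\sI(W;\omega^M)=\sI(W;x)+\Delta$, that is,
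\[
\sI(W;x)=\sI(U;x)-\Delta-\Delta'.
\]
It is therefore enough to prove that
\begin{equation}\label{goal}
\sI(W;S_{t^+})\geq\sI(U;S_t)-\eta(\Delta+\Delta')-\kappa.
\end{equation}

\subsubsection{Case (G)}
By scaling we may assume $\sigma=1$. The variable $W$ depends on $\omega^M$ only through the sample mean $Y$. Thus $\Delta=\bE\,\KL\big(\law(Y|x,W)\,\|\,\cN(A(x),I_m/M)\big)$.

\paragraph{1$^0$.} Talagrand's inequality \cite{Tal} states that any distribution $\nu$ can be coupled with $\cN(\mu,vI_m)$ so that the mean squared distance is at most $2v\,\KL(\nu\|\cN(\mu,vI_m))$. We apply it for each of the finitely many values of $(x,W)$. This yields a random vector $Y'$ such that
\[
\law(Y'|x,W)=\cN(A(x),I_m/M),\qquad\bE\|Y-Y'\|_2^2\leq2\Delta/M.
\]
Let $v=1/t-1/t^+\geq\gamma/T$. Let $\zeta\sim\cN(0,(1/t^+-1/M)I_m)$ and $\zeta'\sim\cN(0,vI_m)$ be independent of each other and of everything else, and put
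\[
S=Y'+\zeta,\qquad Z=Y+\zeta+\zeta'.
\]
Given $(x,W)$, the vector $S$ is distributed as a fresh sample of size $t^+$, so $\sI(W;S)=\sI(W;S_{t^+})$. Since $(W,Y)$ is distributed as $(U,Y)$, we also have $\sI(W;Z)=\sI(U;S_t)$.

\paragraph{2$^0$.} We now use a shifted chain rule, as in \cite{AC}. Let $Q$ be the distribution of $(S,S+\zeta')$, and let $Q_2$ be its second marginal. Then
\begin{align*}
\sI(W;Z)&\leq\bE\,\KL\big(\law(Z|W)\,\|\,Q_2\big)\leq\bE\,\KL\big(\law(S,Z|W)\,\|\,Q\big)\\
&=\sI(W;S)+\bE\,\KL\big(\law(Z|S,W)\,\|\,\cN(S,vI_m)\big).
\end{align*}
Given $(S,W)$, the distribution of $Z$ is a mixture of the distributions $\cN(S+Y-Y',vI_m)$. By convexity, the last term is at most
\[
\frac{\bE\|Y-Y'\|_2^2}{2v}\leq\frac{T\Delta}{M\gamma}=\eta\Delta,
\]
and (\ref{goal}) follows. \qed

\subsubsection{Case (E)}
We extend $\omega^M$ to an infinite sequence $\omega_1,\omega_2,...$ of ``old'' observations, and let $\omega_1',\omega_2',...$ be ``fresh'' ones. Given $x$, all of them are i.i.d., and $W$ is computed from the first $M$ old ones. Put
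\[
H(a,b)=\sI(W;\omega^a,\omega'^{\,b}),\qquad d_a=\sI(W;\omega_{a+1}|x,\omega^a)=\sI(\omega_{a+1};W,\omega^a|x).
\]
We shall exchange old observations for fresh ones at the rate $1+\gamma$.

\paragraph{1$^0$.} We have $d_a=0$ for $a\geq M$, and $\sum_{a<M}d_a=\Delta$. The distribution from which $W$ is drawn is symmetric in $\omega_1,...,\omega_M$. So for $a+2\leq M$ we have $d_a=\sI(\omega_{a+2};W,\omega^a|x)\leq d_{a+1}$. Consequently (cf.\ \cite{BZV}),
\begin{equation}\label{super}
\sum_{a<N}d_a\leq\frac NM\,\Delta\quad\hbox{for all }N\geq0.
\end{equation}

\paragraph{2$^0$.} We claim that for all $a,b\geq0$,
\begin{equation}\label{exchange}
H(a+1,b)-H(a,b)\leq(1+\gamma)\big[H(a,b+1)-H(a,b)\big]+\frac{R+3}\gamma\,d_a+DR\,\e^{-R}.
\end{equation}
Let $Z=(\omega^a,\omega'^{\,b})$. Denote by $q_1$ and $q_2$ the conditional densities of $\omega_{a+1}$ and $\omega'_{b+1}$, respectively, given $(W,Z)$. Given $Z$ alone, both observations have the same density $q_0=\bE[p_x|Z]$. Thus
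\[
\bE[q_1|Z]=\bE[q_2|Z]=q_0,\qquad q_2=\bE[p_x|W,Z]\leq\bar p.
\]
The two increments of $H$ in (\ref{exchange}) equal $\bE\,\KL(q_1\|q_0)$ and $\bE\,\KL(q_2\|q_0)$. By joint convexity of $\KL$,
\[
\bE\,\KL(q_1\|q_2)\leq\sI(\omega_{a+1};W,Z|x)=d_a.
\]
Write $\KL(q\|q')=\int h(q,q')dP$, where $h(q,q')=q\ln(q/q')-q+q'\geq0$. Where $q_2=0$ we have $q_1=0$ almost surely, and the pointwise bounds below are trivial. Elsewhere, with $l=\ln(q_2/q_0)$,
\begin{equation}\label{three}
h(q_1,q_0)=h(q_1,q_2)+h(q_2,q_0)+(q_1-q_2)\,l.
\end{equation}
We split $\Omega$ into two sets, which depend on $Z$ but not on $W$.

{\sl The set $\{q_0\geq\e^{-R}\bar p\}$.} Here $l\leq R$. We use three elementary inequalities:
\begin{itemize}
\item $z(q_1-q_2)\leq h(q_1,q_2)+q_2(\e^z-1-z)$ for all real $z$ (Fenchel's inequality);
\item $\e^z-1-z\leq z^2$ for $z\leq1$;
\item $l^2\leq(2+\max[l,0])(l-1+\e^{-l})$. This is clear for $l\leq0$. For $l>0$, the difference of the two sides is $l-2+(2+l)\e^{-l}$, which vanishes at 0 and is increasing.
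\end{itemize}
Take $z=\lambda l$ with $\lambda=\gamma/(R+2)$, so that $z\leq1$. Since $h(q_2,q_0)=q_2(l-1+\e^{-l})$, we get
\[
(q_1-q_2)\,l\leq\lambda^{-1}h(q_1,q_2)+\lambda q_2l^2\leq\lambda^{-1}h(q_1,q_2)+\gamma\,h(q_2,q_0).
\]
By (\ref{three}), on this set
\[
h(q_1,q_0)\leq(1+\gamma)\,h(q_2,q_0)+\frac{R+3}\gamma\,h(q_1,q_2).
\]

{\sl The set $\{q_0<\e^{-R}\bar p\}$.} Here (\ref{three}) and $q_2\leq\bar p$ give
\[
h(q_1,q_0)=h(q_1,q_2)+q_1l-q_2+q_0\leq h(q_1,q_2)+q_1\ln(\bar p/q_0)-q_2+q_0.
\]
Given $Z$, the conditional expectation of the sum of the last three terms is $q_0\ln(\bar p/q_0)$. This is at most $R\,\e^{-R}\bar p$, because $z\ln(1/z)$ increases on $(0,1/\e)$.

Integrating the two bounds over $\Omega$ and taking expectations, we obtain (\ref{exchange}).

\paragraph{3$^0$.} Let $g(\alpha,\beta)=\bE H(N_\alpha,N'_\beta)$, where $N_\alpha$ and $N'_\beta$ are independent Poisson variables with means $\alpha$ and $\beta$. The function $H$ is bounded by the entropy of $W$. So $g$ is smooth, and its partial derivatives are the expected increments of $H$. By (\ref{exchange}), for $0\leq s\leq t$,
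\[
\frac d{ds}\,g\big(s,(1+\gamma)(t-s)\big)\leq\frac{R+3}\gamma\,\bE\,d_{N_s}+DR\,\e^{-R}.
\]
By (\ref{super}), $\int_0^t\bE\,d_{N_s}\,ds=\bE\sum_{a<N_t}d_a\leq t\Delta/M$. Recalling that $M=16T(R+3)/\gamma$, we conclude that
\begin{equation}\label{path}
g(t,0)\leq g(0,t^+)+\eta\Delta+\kappa=\sI(W;S_{t^+})+\eta\Delta+\kappa.
\end{equation}

\paragraph{4$^0$.} For $N\leq M$ we have $\sI(W;\omega^N)=\sI(U;\omega^N)$. For $N>M$ we have
\[
\sI(W;\omega^N)\geq\sI(U;\omega^M)=\sI(U;x)-\Delta'\geq\sI(U;\omega^N)-\Delta'.
\]
Since $\Prob\{N_t>M\}\leq t/M\leq\eta$, it follows that $g(t,0)\geq\sI(U;S_t)-\eta\Delta'$. Together with (\ref{path}), this proves (\ref{goal}). \qed

\subsection{Proof of Proposition \ref{prop:dec}}\label{pr:dec}
Let $W$ be the statistic built in Section \ref{sec:constr}, so that $\pi_W=\pi^R$.

\paragraph{1$^0$.} We claim that $\bE\,G_T(\pi^0)\leq B$, where $B=TD$ in case (E) and $B=m$ in case (G).

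In case (E), $\sI(x;\omega_1)\leq\bE\,\KL(p_x\|\bar p/D)\leq\ln D$, whence $\sI(x;S_T)\leq T\ln D\leq TD$.

In case (G), let $Y$ be the mean of the $T$ initial observations, and let ${\sf h}$ denote differential entropy. Then
\[
\sI(x;S_T|Y)={\sf h}(S_T|Y)-{\sf h}(S_T|x)\leq{\sf h}(S_T-Y)-{\sf h}(S_T|x)=\tfrac m2\ln2.
\]
The information $\sI(x;S_T)$ is a uniformly continuous function of the prior on the simplex, and $\pi^0$ lies in the same cell as the posterior given $Y$. For small enough cells we thus get $\sI(x;S_T|W_0)\leq m$, and the claim follows.

\paragraph{2$^0$.} We claim that
\[
\bE\big[G_{t_j}(\pi^j)\,\big|\,W_0,...,W_{j-1}\big]\leq\tfrac12G_{t_{j-1}}(\pi^{j-1})+\kappa.
\]
If $G_{t_j}(\pi^{j-1})\leq\frac12G_{t_{j-1}}(\pi^{j-1})$, this is obvious. Otherwise, note that the new observations are independent of the past given $x$. So (\ref{chain}) and Lemma \ref{lem:imit} apply to the prior $\pi^{j-1}$, and conditionally on the past
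\[
\bE\,G_{t_j}(\pi^j)\leq\bE\,G_{t_{j-1}}(\pi^j)\leq G_{t_{j-1}}(\pi^{j-1})-G_{t_j}(\pi^{j-1})+\kappa\leq\tfrac12G_{t_{j-1}}(\pi^{j-1})+\kappa.
\]
Iterating, we get
\begin{equation}\label{small}
\bE\,G_{t_R}(\pi_W)\leq2^{-R}B+2\kappa\leq\delta/16.
\end{equation}
In case (G) the last inequality is the definition of $R$. In case (E), both $2^{-R}$ and $R\,\e^{-R}$ are at most $\e^{-R/2}\leq\delta/(64TD)$.

\paragraph{3$^0$.} For each value of $W$, let $U$ maximize $\sI(U;S_{t_R})-2\eta\,\sI(U;x)$ under the prior $\pi_W$. The maximum is attained and is nonnegative. Hence, under this prior, $\eta\,\sI(U;x)\leq\Phi_{t_R}(U)\leq G_{t_R}(\pi_W)$. Averaging over $W$ and using (\ref{small}), we obtain (ii).

Next, (\ref{chain}) holds equally with $2\eta$ in place of $\eta$, and for a maximizer its right-hand side is zero. So under each prior $\pi_{W,U}$, every feature $U'$ satisfies $\sI(U';S_{t_R})\leq\frac18\sI(U';x)$.

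Finally, $\sI(U';\omega^K)\leq2\,\sI(U';S_{t_R})$. In case (G) this is clear, since $t_R\geq4K$. In case (E) it follows from $\Prob\{N_{t_R}<K\}\leq\Prob\{N_{4K}<K\}\leq4/9$, by the Chebyshev inequality. This proves (i). \qed

\subsection{Proof of Proposition \ref{prop:main}}\label{pr:main}
\paragraph{1$^0$.} Let $\pi$ be a prior with $\pi\{f\leq a\}\geq1/5$ and $\pi\{f\geq b\}\geq1/5$. Suppose that $\widehat f$ is $(\rho,1/10)$-reliable with $\rho<(b-a)/2$. Let $\psi\in[0,1]$ be the conditional probability, given the observations, that $\widehat f\geq(a+b)/2$, and let $u(x)=\bE[\psi|x]$. Then $u\leq0.1$ on $\{f\leq a\}$ and $u\geq0.9$ on $\{f\geq b\}$, so that
\begin{equation}\label{varu}
\Var\{u\}\geq\tfrac15\cdot2\cdot(0.4)^2>\tfrac1{16}.
\end{equation}
If $\pi$ is $K$-opaque, Lemma \ref{lem:var} gives $\Var\{u\}\leq\frac14\Var\{\psi\}\leq\frac1{16}$, a contradiction. This proves (i).

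\paragraph{2$^0$.} We need the minimax theorem in the following form.
\begin{quote}
(!) {\sl Let $\cal Z$ be a countable set of decisions, and let $\Gamma(x,z)\geq0$ be a gain such that $\Gamma(x,\cdot)$ has finite support for every $x$. Suppose that for every prior some randomized rule based on $\omega^n$ has average gain $\geq v$. Then some such rule has expected gain $\geq v$ for every $x\in X$.}
\end{quote}
To see this, consider the collections $\{\phi_z\in L_\infty(P^n)\}_{z\in\cal Z}$ with $\phi_z\geq0$ and $\sum_z\phi_z\leq1$. They form a convex set, compact in the product of the weak$^*$ topologies. The expected gain at $x$ is a continuous linear function on this set. For any finite subset of $X$, the separation theorem and the premise provide a collection with gain $\geq v$ at all points of the subset. By compactness, one collection serves all of $X$. The missing probability $1-\sum_z\phi_z$ can be assigned to any decision.

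\paragraph{3$^0$.} Assume that $\Mod(K)<\infty$, fix $\tau>0$, and set $\rho=\Mod(K)+\tau$. For a $K$-opaque prior, take the smallest $a$ and the largest $b$ admissible in the definition of the spread. Then $f(x)\in[a,b]$ with probability $\geq3/5$. So $f(x)$ is, with this probability, within $\rho$ of some point of the grid ${\cal Z}=\tau{\mathbf Z}$.

Now let $\pi$ be an arbitrary prior, and apply Proposition \ref{prop:dec} with $\delta=1/200$. Let $c(W,U)\in\cal Z$ be the grid point just found for $\pi_{W,U}$. Consider the estimate which computes $W$, draws $U'$ from the conditional distribution of $U$ given $W$, and outputs $c(W,U')$.

The divergence of $\law(x,W,U)$ from $\law(x,W,U')$ equals $\sI(U;x|W)\leq\delta$. By Pinsker's inequality, their total variation distance is at most $1/20$. Hence the estimate is within $\rho$ of $f(x)$ with average probability at least $11/20$. It uses at most $n=\lceil O(1)\vartheta(K)K\rceil$ observations, where $n$ does not depend on $\pi$.

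By (!), there is an estimate based on $\omega^n$ which is within $\rho$ of $f(x)$ with probability $\geq11/20$ for every $x\in X$. Run it on $\lceil200\ln(1/\epsilon)\rceil$ independent batches and take the median. By Hoeffding's inequality, the result is $(\rho,\epsilon)$-reliable. Since $\tau>0$ is arbitrary, (ii) follows. \qed

\subsection{Proof of Proposition \ref{prop:iso}}\label{pr:iso}
\paragraph{1$^0$.} Let $\pi$ be 1-opaque at noise level $s$, and let $y=A(x)+s\xi$. By Lemma \ref{lem:var} and the Gaussian Poincar\'e inequality,
\[
\Var\{\psi(y)\}=\Var\{\bE[\psi|x]\}+\bE\,\Var\{\psi|x\}\leq\tfrac14\Var\{\psi(y)\}+s^2\bE\|\nabla\psi(y)\|_2^2.
\]
So $\pi$ is $s$-isoperimetric. One observation at noise level $\sigma$ is at least as informative as $\lfloor s^2/\sigma^2\rfloor$ observations at noise level $s$. The upper bound now follows from Proposition \ref{prop:main}(ii), applied at noise level $s$ with $K=1$.

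\paragraph{2$^0$.} Let $\pi$ be $s$-isoperimetric with $s=\sigma/3$, and suppose that some estimate is $(\rho,1/10)$-reliable with $\rho<\Spr(f,\pi)$. Define $\psi$ and $u$ as in item 1$^0$ of Section \ref{pr:main}, and put $\widetilde\psi(y)=\bE\,\psi(y+\sqrt8s\xi)$. Then $u(x)=\bE\,\widetilde\psi(A(x)+s\xi)$. Since $0\leq\psi\leq1$,
\[
\|\nabla\widetilde\psi\|_2\leq\frac{\bE\max[\xi_1,0]}{\sqrt8s}\leq\frac1{2\sqrt8s}.
\]
By (\ref{poinc}), $\Var\{u\}\leq\Var\{\widetilde\psi(y)\}\leq1/16$, which contradicts (\ref{varu}). \qed

\subsection{Proof of Proposition \ref{prop:vec}}\label{pr:vec}
\paragraph{1$^0$.} Applying Lemma \ref{lem:var} to each entry of $f$, we see that the Bayes quadratic risk under a $K$-opaque prior is at least $\frac34\bE\|f-\bE f\|_2^2$. This is the lower bound in (i).

For an arbitrary prior, take $W$ and $U$ from Proposition \ref{prop:dec}. The means of $f$ under two priors differ in norm by at most $\ell$ times the total variation distance between the priors. By Pinsker's inequality,
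\[
\bE\|f-\bE[f|W]\|_2^2=\bE\|f-\bE[f|W,U]\|_2^2+\bE\|\bE[f|W,U]-\bE[f|W]\|_2^2\leq V(K)+\tfrac12\delta\ell^2.
\]
Let $\cal Z$ be a finite $\frac12\sqrt\delta\,\ell$-net in the convex hull of $f(X)$. Rounding $\bE[f|W]$ to $\cal Z$ adds at most $\frac14\delta\ell^2$ to the risk. It remains to apply (!) with $\Gamma(x,z)=\ell^2-\|z-f(x)\|_2^2$.

\paragraph{2$^0$.} For the upper bound in (ii), we repeat item 3$^0$ of Section \ref{pr:main} with a finite $\tau$-net in the role of $\cal Z$. Instead of the median, we output one of the estimates which lies within $2\rho$ of more than half of them. When more than half of the estimates are within $\rho$ of $f(x)$, such a choice exists and is within $3\rho$ of $f(x)$.

\paragraph{3$^0$.} For the lower bound in (ii), let $\pi$ be $K$-opaque. Then $\sI(x;\omega^K)\leq C$, where $C=K\ln D$ in case (E) and $C=m$ in case (G). The latter holds because Lemma \ref{lem:var} with linear $\psi$ gives ${\rm Cov}\{A(x)\}\preceq\frac{\sigma^2}{3K}I_m$. We choose $J$ so that $4^{1-J}C\leq1/50$.

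Draw $x_0\sim\pi$. For $i=1,...,J$, draw a batch of $K$ observations from $p_{x_{i-1}}$, and then draw $x_i$ from the posterior given this batch. Each of $x_{i-1}$ and $x_i$, paired with the batch, has the joint distribution of $(x,\omega^K)$. So if a $(\rho,1/(10J))$-reliable estimate exists, then with probability $\geq4/5$ all consecutive values $f(x_{i-1})$, $f(x_i)$ are within $2\rho$ of each other.

Since $x_0$ is a feature of $x_{i-1}$, opacity gives $\sI(x_0;x_i)\leq\frac14\sI(x_0;x_{i-1})$. As $\sI(x_0;x_1)\leq C$, we get $\sI(x_0;x_J)\leq1/50$. By Pinsker's inequality, two independent draws from $\pi$ have values of $f$ within $2J\rho$ of each other with probability at least $4/5-1/10$. Hence some ball of radius $2J\rho$ contains $f(x)$ with probability $\geq3/5$. \qed

\end{document}
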